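\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newcommand{\geh}{\mathfrak{g}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{I^*}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Lab}{\overline{\Lambda}}
\newcommand{\Qb}{\overline{Q}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\et}{\widetilde{e}}
\newcommand{\ft}{\widetilde{f}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

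\begin{document}

\title{The $X=M$ conjecture for all affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hatayama, Kuniba, Okado, Takagi, Tsuboi and Yamada conjectured that the
one-dimensional sum of any tensor product of Kirillov--Reshetikhin crystals
is given by a fermionic formula. This is known for the nonexceptional affine
types. In the exceptional types not even the existence of the crystals was
known in general. We show by a uniform argument that every
Kirillov--Reshetikhin module has a crystal pseudobase, and we prove the
fermionic formula for arbitrary tensor products. We also show that the
crystals have the conjectured level and are perfect when they are expected
to be.
\end{abstract}

\maketitle

\section{Introduction}

The fermionic formula $M$ is a sum of products of $q$-binomial coefficients
attached to a dominant weight and a tensor product of Kirillov--Reshetikhin
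(KR) modules $W^{a,s}$. It arose from counting solutions of the Bethe
equations. The corner transfer matrix method attaches a second polynomial to
the same data. This is the one-dimensional sum $X$, which counts paths
(classical highest weight elements of the crystal) by energy. For symmetric
powers in type $A^{(1)}_n$ both are Kostka polynomials up to normalization,
and their equality is explained by a bijection between paths and rigged
configurations \cite{KKR,KSS}. It was conjectured in \cite{HKOTY,HKOTT} that
all KR modules have crystals $B^{a,s}$ and that $X=M$ in every affine type.

Okado, Schilling and Shimozono \cite{OSS} proved $X=M$ for tensor powers of
$B^{1,1}$ in the nonexceptional types, by constructing such a bijection. These
types are now completely understood. The crystals exist \cite{OS}, their
perfectness is settled \cite{FOS}, and $X=M$ holds for all tensor products
\cite{Na1,OSSc}.

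In the exceptional types the results are partial. The crystal $B^{a,s}$ is
known to exist for $s=1$ \cite{Ka4}, in types $G^{(1)}_2$ and $D^{(3)}_4$
\cite{Na3}, for multiplicity free modules \cite{BS}, and for nodes at distance
two from $0$ \cite{NS}; see \cite{JS} for recent work on special cases. The
equality $X=M$ is known for products of the $B^{a,1}$ \cite{LNSSS,Sc} and for
some further families, such as products attached to minuscule nodes
\cite{OSa,Sc}.

The aim of this paper is to prove existence and $X=M$ for all nodes, all $s$
and all tensor products (Theorem \ref{thm:main}). As in \cite{OS,Na3,NS},
existence means a crystal pseudobase, that is, a crystal base up to signs. Our
proof is not bijective: it shows that paths and rigged configurations have the
same generating function, but gives no algorithm matching them. We do not treat
the level-restricted version of the conjecture.

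Several ideas are borrowed. Polarizations were used to construct crystals in
\cite{KMN}. Our proof of positivity transplants to the $T$-system the
complementary series argument of Tadi\'c \cite{Ta} for Speh representations.
The link between PBW monomials and crystals goes back to Lusztig and Saito
\cite{Lu,Sa}. The filtration we use is the quantum analogue of the one defining
fusion products, which Naoi \cite{Na1} applied to $X=M$; the relation between
energy and Demazure modules appears in \cite{FSS,ST}. The recursion for the
fermionic formula is from \cite{HKOTY,HKOTT}, and the product formula
\eqref{eq:product} is a crystal analogue of one of Mozgovoy \cite{Mo}.

\section{Quantum affine algebras and crystals}

\subsection{Affine algebras}
Our notation mostly follows \cite{HKOTT,OSS}. Let $\geh$ be an affine algebra
with nodes $I=\{0,\dots,n\}$, and let $\I=I\setminus\{0\}$. Type
$A^{(2)}_{2n}$ is covered by \cite{OS,FOS,OSSc}, and we exclude it from now on.
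The classical subalgebra has fundamental weights $\Lab_a$ and positive root
cone $\Qb_+$. The invariant form is normalized by $(\La_0|\delta)=1$, so that
$(\alpha_a|\alpha_a)=2t_a^\vee/t_a$ for $a\in\I$. Here
$t_a,t^\vee_a\in\{1,2,3\}$, with $t_a^\vee=1$ in untwisted types and $t_a=1$ in
twisted types. Put $\xi_a=t_a\Lab_a$, so that
$(\xi_a|\alpha_b)=t_a^\vee\delta_{ab}$. An element of the root lattice is
written $\eta=\overline\eta+(\deg\eta)\delta$ with $\overline\eta$ classical.

\subsection{Kirillov--Reshetikhin modules}
The quantum parameter is called $v$. Let $K$ be the real closed field of real
Puiseux series in $v$, with $v$ a positive infinitesimal. Let $\val$ be its
valuation, $A$ the valuation ring and $\mm$ the maximal ideal. The sign
$\equiv$ denotes congruence modulo $\mm$. Spectral parameters and roots of
polynomials may lie in the algebraic closure $K(\sqrt{-1})$.

Let $U=U'_v(\geh)$ have generators $e_i,f_i,k_i$ and coproduct
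$e_i\mapsto e_i\otimes k_i^{-1}+1\otimes e_i$,
$f_i\mapsto f_i\otimes1+k_i\otimes f_i$. We take $v_i=v$ for short simple
roots. The subalgebra $U^+$ generated by the $e_i$ is graded by the affine root
lattice. For a module $W$, let $W(z)$ be its twist by $e_0\mapsto ze_0$,
$f_0\mapsto z^{-1}f_0$.

A symmetric form on $W$ is invariant if distinct weight spaces are orthogonal
and $(e_iw,w')=(w,v_i^{-1}k_i^{-1}f_iw')$. It then pairs $W(z)$ invariantly
with $W(z^{-1})$. We call $W$ \emph{polarized} if it has a positive definite
invariant form. In that case $\LL=\{w\mid (w,w)\in A\}$ is a crystal lattice,
and tensor products of polarized modules are polarized \cite{KMN}.

Put $\kappa_a=v_a^{1/t_a^\vee}$. The KR module $W^{a,s}$ is the simple
submodule of
\[
W^{a,1}(\kappa_a^{1-s})\otimes W^{a,1}(\kappa_a^{3-s})\otimes\dots\otimes
W^{a,1}(\kappa_a^{s-1})
\]
containing the extremal vectors, where $W^{a,1}$ is Kashiwara's fundamental
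module. We work with lowest weights, and write $W^a_s$, or just $W_s$, for the
KR module of lowest weight $-s\Lab_a$. In any tensor product of KR modules, $u$
denotes the lowest weight vector, which is extremal. The product is
\emph{cyclic} if $u$ generates it. A vector of weight $\wt(u)+\beta$ has
\emph{depth} $\beta$. Normalized $R$-matrices send $u$ to $u$. We use the
following facts.

\begin{enumerate}
\item[(K1)] $W_s$ has a unique invariant form with $(u,u)=1$, and it is
$\Z[v^{\pm1}]$-valued on the integral form generated by $u$ \cite{OS}. The
module $W_1$ is polarized, its lattice is spanned by a global basis, and each
element of the canonical basis of $U^+$ sends $u$ to zero or to a global basis
element \cite{Ka2,Ka4,N2}.
\item[(K2)] $W_s(z)\otimes W_s$ is simple unless $z$ is a root of unity times
$v^k$ with $k\in\Z$ and $|k|\ge2\val\kappa_a$. The module
$W_s(\kappa_a)\otimes W_s(\kappa_a^{-1})$ has two composition factors,
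$W_{s+1}\otimes W_{s-1}$ and a module $S$. The latter is a tensor product of
twists of KR modules, with lowest weight $-2s\Lab_a+s\alpha_a$
\cite{N1,H1,H2}. The normalized $R$-matrix from $W_s(x^{-1})\otimes W_s(x)$ has
at most a simple pole at $x=\kappa_a$ \cite[\S4]{KKOP}.
\item[(K3)] $W_s(z)\otimes W_{s'}$ is cyclic if and only if the normalized
$R$-matrix from it has no pole at $z$ \cite[Theorem 3.12]{KKKO}.
\item[(K4)] The Drinfeld generators at a node $a\in\I$ generate a quantum
affine $\mathfrak{sl}_2$, and $x^+_{a,k}$ has weight
$\alpha_a+kt_a^\vee\delta$. The depths $j\alpha_a$, $j\ge0$, of a simple module
form the simple module of this subalgebra with the corresponding Drinfeld
polynomial \cite{CP,H2}.
\item[(K5)] In a finite-dimensional module, a weight-graded subspace stable
under $U^+$ is a submodule. Indeed, the sum of its weights has level zero and
is nonnegative on each $h_i$, so it vanishes; this forces stability under each
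$f_i$.
\end{enumerate}

\subsection{Crystals and one-dimensional sums}
We use Kashiwara's order of tensor factors, which is opposite to that of
\cite{OSS}. Thus $\et_i$ acts on the left factor of $b\otimes b'$ exactly when
$\vp_i(b)\ge\ve_i(b')$. The combinatorial $R$-matrix is the isomorphism
$B\otimes B'\to B'\otimes B$. The local energy $H$ on $B\otimes B'$ vanishes at
$u\otimes u$ and is constant along classical arrows. Under $\et_0$ it increases
by one if $\et_0$ acts on the right factor in both orders, decreases by one if
$\et_0$ acts on the left factor in both orders, and is otherwise unchanged.

For a KR crystal put $D(b)=H(u\otimes b)$. For a tensor product put
\begin{equation}\label{eq:energy}
D(b_1\otimes\dots\otimes b_N)=\sum_{j=1}^N m_j(b),\qquad
m_j(b)=D(b_j^{(1)})+\sum_{i<j}H(b_i\otimes b_j^{(i+1)}),
\end{equation}
where $b_j^{(i)}$ is obtained by moving $b_j$ to position $i$ with
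combinatorial $R$-matrices. Our $H$ and $D$ are the $\overline H$ and
$\overline D$ of \cite{OSS}. Let $L=(L^{(a)}_s)$ be a finitely supported matrix
of nonnegative integers. Define
\[
\Xb(\la,L;q)=\sum_b q^{D(b)},
\]
summed over the classical highest weight elements of weight $\la$ in
$\bigotimes_{a,s}(B^{a,s})^{\otimes L^{(a)}_s}$.

\section{The fermionic formula and the main theorem}

For a finitely supported matrix $\nu=(m^{(a)}_i)$ of nonnegative integers put
$|\nu|=\sum i\,m^{(a)}_i\alpha_a$ and
\begin{align*}
\gamma^{(a)}_i&=\sum_k\min(i,k)L^{(a)}_k,\qquad
p^{(a)}_i=\gamma^{(a)}_i-\frac1{t_a^\vee}\sum_{b,k}(\alpha_a|\alpha_b)
\min(t_bi,t_ak)m^{(b)}_k,\\
cc(\nu)&=\frac12\sum_{a,b,j,k}(\alpha_a|\alpha_b)\min(t_bj,t_ak)
m^{(a)}_jm^{(b)}_k,\\
M_\nu&=q^{cc(\nu)}\prod_{a,i}
\qbin{p^{(a)}_i+m^{(a)}_i}{m^{(a)}_i}_{q^{t_a^\vee}},\qquad
\qbin{p+m}{m}_q=\prod_{j=1}^m\frac{1-q^{p+j}}{1-q^j}.
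\end{align*}
Let $\la_L=\sum sL^{(a)}_s\Lab_a$. For dominant $\la$, the fermionic formula
$\Mb(\la,L;q)$ is the sum of the $M_\nu$ with $|\nu|=\la_L-\la$ and all
$p^{(a)}_i\ge0$. It is the generating function of rigged configurations.

\begin{theorem}\label{thm:main}
Let $a\in\I$, $s\ge1$ and $\ell=\lceil s/t_a\rceil$.
\begin{enumerate}
\item $W^{a,s}$ is polarized and has a crystal pseudobase. Its crystal
$B^{a,s}$ is simple, and combinatorial $R$-matrices and local energies exist
for all tensor products.
\item $B^{a,s}$ has level $\ell$, and it is perfect if $t_a$ divides $s$. It
has an element $b^\natural$ with $\vp(b^\natural)=\ell\La_0$ such that
\begin{equation}\label{eq:natural}
D(b)=H(b^\natural\otimes b)-H(b^\natural\otimes u)\qquad
\text{for all $b\in B^{a,s}$.}
\end{equation}
\item $\Xb(\la,L;q)=\Mb(\la,L;q)$ for all $L$ and all dominant $\la$.
\end{enumerate}
\end{theorem}

Equation \eqref{eq:natural} says that $D$ is the energy used in \cite{HKOTT}.
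The condition $\vp(b^\natural)=\ell\La_0$ determines $b^\natural$ when $t_a$
divides $s$, by perfectness, and when $s=1$, by \cite{Ka5}. In the other cases
we do not claim uniqueness; the proof singles out one such element. Theorem
\ref{thm:main} is proved in section \ref{sec:proof}.

We need two known results about $M$. First, $\Mb(\la,L;q)$ is unchanged if the
conditions $p^{(a)}_i\ge0$ are dropped \cite{DK,Li1,Li2}. Second, $X=M$ holds,
with the energy \eqref{eq:natural}, in type $A^{(1)}_1$ \cite{KSS} and in every
type when all factors have $s=1$ \cite{LNSSS,OSSc,Sc}.

\section{Lusztig data and the filtration}

\subsection{Lusztig data}
Fix $\xi_0\in\sum_a\Z_{>0}\xi_a$ such that translation by $-\xi_0$ lies in the
Weyl group. Repeat a reduced word for it periodically, to get
$(i_1,i_2,\dots)$. The roots $\beta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$
are exactly the positive real roots with positive classical part. Let $T_i$ be
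Lusztig's operator $T'_{i,1}$ and put
$E_k=T_{i_1}\cdots T_{i_{k-1}}(e_{i_k})\in U^+$. For a finitely supported
sequence $\bc$ of nonnegative integers put
$E^\bc=E_1^{(c_1)}E_2^{(c_2)}\cdots$ and $\deg\bc=\sum c_k\deg\beta_k$.

Starting from $u_0=u$, let $u_k$ be the extremal vector obtained from $u_{k-1}$
by the maximal divided power of $e_{i_k}$. Then $f_{i_k}u_{k-1}=0$ and
$T_{i_k}u_k=u_{k-1}$. With $\theta_{i,c}=e_i^{(c)}T_i$ we get, for large $m$,
\begin{equation}\label{eq:theta}
E^\bc u=\theta_{i_1,c_1}\cdots\theta_{i_m,c_m}u_m.
\end{equation}

\begin{lemma}\label{lem:theta}
$\theta_{i,c}$ preserves every crystal lattice. Modulo $\mm$ it kills the image
of $\ft_i$. It sends a class $b$ of $h_i$-weight $m$ with $\et_ib=0$ to
$\ft_i^{\,m-c}b$ if $c\le m$, and to $0$ otherwise.
\end{lemma}
\begin{proof}
Let $e_iw=0$, where $w$ has $h_i$-weight $j+h$. By \cite[5.2.2]{Lu},
\[
\theta_{i,c}f_i^{(j)}w=(-1)^jv_i^{j(h+1)}\frac{[j+c]_i!}{[j]_i!\,[c]_i!}
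f_i^{(h-c)}w
\]
for $c\le h$, and the left side vanishes for $c>h$. The coefficient has order
$j(h+1-c)\ge j$ in $v_i$.
\end{proof}

Let $W$ be a tensor product of polarized KR modules. The nonzero classes in
$\LL/\mm\LL$ obtained from $\pm u$ by Kashiwara operators form a pseudobase of
their span, by the argument of \cite{KMN}. Indeed, quantum integers are units
in $\Z((v))$, so by (K1) these classes have integer inner products. Their norms
are at most one, so they have norm one and are pairwise orthogonal up to sign.
The orthogonal projections $\ft_i^k\et_i^k$ therefore fix or kill each of them.
By Lemma \ref{lem:theta} their span is also stable under the $\theta_{i,c}$.

For such a class $b=b_0$ define
\[
c_k(b)=\vp_{i_k}(b_{k-1}),\qquad b_k=\et_{i_k}^{\max}b_{k-1}.
\]
We say that $b$ \emph{terminates} if $b_k=\pm u_k$ for large $k$. By
\eqref{eq:theta} and Lemma \ref{lem:theta}, the vector $w_b=E^{\bc(b)}u$ is then
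congruent to $\pm b$, and every other $E^\bc u$ lies in $\mm\LL$.

Call $W$ \emph{spanned} if the $E^\bc u$ span $\LL$. Equivalently, $W$ has a
crystal pseudobase, with crystal $B$, all of whose elements terminate. Such a
$B$ is connected. It is simple, because an extremal element $b$ is conjugate to
each $b_k$ under the Weyl group.

\subsection{The filtration}
Let $F^k=\sum_{\deg\eta\le k}U^+_\eta u$. This is a module for the classical
subalgebra. For cyclic $W$ the $F^k$ exhaust $W$ by (K5), and
$\gr W=\bigoplus F^k/F^{k-1}$ is a graded quotient of $U^+$. Call a polarized
$W$ \emph{tight} if, for all $k$,
\[
\LL\cap F^k=\sum_{\deg\bc\le k}A\,E^\bc u .
\]
We also use this notion one depth at a time. A spanned module satisfies
$\dim F^k\ge\#\{b\mid\deg\bc(b)\le k\}$, and it is tight exactly when equality
holds for all $k$. In that case $\deg\bc(b)$ is constant on classical
components. A polarized KR module is tight in each depth $j\alpha_i$, since that
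weight space is spanned by $e_i^{(j)}u$ and $e_i^{(j)}$ is one of the $E^\bc$.

Let $W_{(1)},\dots,W_{(N)}$ be spanned tensor products of KR modules, with
product $W$. For indeterminates $z=(z_1,\dots,z_N)$ put
\[
\NN=K[z]\,U^+u\subset W_{(1)}(z_1)\otimes\dots\otimes W_{(N)}(z_N).
\]
We regard each $w_b$ as a homogeneous element of $\NN$. Let $P(z)$ be the
determinant of the $w_b$ in a basis of $\LL$ lifting $B$.

\begin{prop}\label{prop:tensor}
\begin{enumerate}
\item $W$ is spanned, and the combinatorial $R$-matrices and local energies
exist. Moreover $w_b\equiv\pm\prod_jz_j^{m_j(b)}\,b$ and $\deg\bc(b)=D(b)$.
\item Suppose that all $W_{(j)}$ are tight in the depths $\le\beta$. Then in
depth $\beta$ the $w_b$ are a $K[z]$-basis of $\NN$. Hence $W$ is tight there.
For every cyclic specialization of $z$ the $w_b$ are a basis adapted to the
filtration, and the associated graded module is $\NN/(z)\NN$.
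\item If $W_{(1)},\dots,W_{(N-1)}$ are tight, then $P$ is a monomial times a
polynomial in the $z_j/z_{j+1}$ that is congruent to $\pm1$. In particular the
specializations with all $\val(z_j/z_{j+1})\ge0$ are cyclic.
\end{enumerate}
\end{prop}
\begin{proof}
(1) We have
\begin{equation}\label{eq:emax}
\et_i^{\max}(b\otimes b')=\et_i^{\max}b\otimes
\et_i^{\max(0,\ve_i(b')-\vp_i(b))}b'.
\end{equation}
So the first factor moves as if it were alone. Once it equals $u_{k-1}$ it has
$\vp_{i_k}=0$, and from then on the second factor moves as if it were alone. By
periodicity of the word, every element terminates. Lemma \ref{lem:theta}
applied to $\LL[z^{\pm1}]$ gives $w_b\equiv\pm\prod z_j^{n_j(b)}b$, with
$\sum n_j(b)=\deg\bc(b)$ and $n_1(b)=\deg\bc(b_1)$.

The normalized $R$-matrix sends $E^\bc u$ to $E^\bc u$. Over the valuation ring
of the Gauss norm on $K(z)$, these vectors span the lattices for both orders.
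The $R$-matrix therefore induces an isomorphism of affinized crystals, which
preserves $\bc$ and has the form
\[
z_1^{k_1}b\otimes z_2^{k_2}b'\longmapsto
z_2^{k_2-H}\tilde b'\otimes z_1^{k_1+H}\tilde b .
\]
Compatibility with the $\et_i$ says that $H$ is the local energy. For two equal
factors the combinatorial $R$-matrix is the identity, and
$\bc(u\otimes b)=\bc(b)$. Hence $\deg\bc(b)=H(u\otimes b)$. Moving the $j$-th
factor to the front now gives $n_j=m_j$.

(2) The module $\NN$ lies in $K[z_1]U^+u\otimes(\text{the other factors})[z]$.
By tightness of $W_{(1)}$, every monomial $z^kb$ in the reduction of an element
of $\NN\cap\LL[z]$ has $k_1\ge m_1(b)$. Applying $R$-matrices, we get
$k_j\ge m_j(b)$ for all $j$. So the reduction is spanned over $\mathbb R[z]$ by
the classes of the $w_b$. Each homogeneous piece is finite-dimensional, and the
first claim follows. After specializing $z$, the $w_b$ with $D(b)\le k$ still
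span $F^k$. This gives the remaining claims.

(3) Let $j<N$. By (2), $P$ is divisible by the determinant for the first $j$
factors, raised to the dimension of the remaining ones. So every monomial of
$P$ has degree at least $\sum_b\sum_{i\le j}m_i(b)$ in $z_1,\dots,z_j$. Since
$P$ is homogeneous and congruent to $\pm\prod_{i,b}z_i^{m_i(b)}$, the claim
follows.
\end{proof}

\subsection{Graded modules}
Let $G(b)$, $b\in B(\infty)$, be the canonical basis of $U^+$. Let
$S_m\colon B(\infty)\to B(\infty)$ be the similarity map of \cite{Ka3}. It
multiplies weights and string lengths by $m$ and commutes with the involution
$*$. For $\xi\in\sum_a\Z_{\ge0}\xi_a$, let $\HH(\xi)$ be the quotient of $U^+$
by the left ideal generated by the $U^+_\eta$, $\eta\ne0$, such that
\[
\overline\eta\notin\Qb_+\setminus\{0\},\qquad\text{or}\qquad
\overline\eta=\alpha_a\text{ and }\deg\eta\ge(\xi|\alpha_a)
\text{ for some }a.
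\]

\begin{lemma}\label{lem:H}
\begin{enumerate}
\item The weights of $\HH(\xi)$ satisfy $\deg\eta\le(\xi|\overline\eta)$.
\item The nonzero images of the $G(b)$ form a basis of $\HH(\xi)$. Their index
set $B(\xi)$ satisfies $S_m^{-1}B(\xi)=B(\xi)$.
\item Let $U^+y$ be a finite-dimensional graded quotient of $U^+$ whose nonzero
weights have $\overline\eta\in\Qb_+\setminus\{0\}$. Then
$\sum_bA\,G(b)y=\sum_\bc A\,E^\bc y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $u_\mu$ be the extremal vector of weight $\mu=k(\La_0-\xi)$, modulo
$\delta$, in an integrable highest weight module of level $k$. The Demazure
module $U^+u_\mu$ is a quotient of $\HH(\xi)$. At $v=1$, the relations of
$\HH(\xi)$ generate the root spaces of all positive roots $\beta$ with
$\deg\beta\ge(\xi|\overline\beta)$. So $\dim\HH(\xi)_\eta$ is at most the number
of PBW monomials of weight $\eta$ in the remaining roots. For $k\gg0$ this is
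the corresponding weight multiplicity of $U^+u_\mu$, by the presentation of
Demazure modules \cite{Ma}. Thus the two modules agree in any given weight once
$k$ is large. This proves (1).

By \cite[\S8.2]{Ka2}, the nonzero $G(b)u_\mu$ are the global basis of
$U^+u_\mu$. They are indexed by those $b$ whose image in the crystal of the
modified algebra, at weight $\mu$, is extremal for the $*$-crystal structure.
Similarity preserves and reflects this condition, which proves (2).

In (3), $U^+y$ is a quotient of $\HH(r\xi_0)$ for large $r$, so we may replace
$y$ by $u_\mu$ with $\xi=r\xi_0$. The Demazure crystal consists of the elements
that reach the highest weight under
$\et_{i_1}^{\max},\et_{i_2}^{\max},\dots$ within $r$ periods \cite{Ka1}. Now
apply \eqref{eq:theta} and Lemma \ref{lem:theta}.
\end{proof}

Fix $a$ and $s$, and define
\[
\PP_1=\HH(\xi_a)/U^+e_a^{s+1},\qquad \PP_2=\HH(2\xi_a)/U^+e_a^{2s+1}.
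\]
Let $\PP_3$ be the quotient of $\PP_2$ by the submodule generated by its weight
space $s(\alpha_a+t_a^\vee\delta)$. The left ideal $U^+e_a^m$ is spanned by the
$G(b)$ with $\ve_a^*(b)\ge m$. So the nonzero images of the $G(b)$ form bases of
$\PP_1$ and $\PP_2$.

\begin{lemma}\label{lem:P}
The dimensions of $\PP_1$, $\PP_2$, $\PP_3$ are at most $\dim W_s$,
$(\dim W_s)^2$ and $\dim W_{s+1}\dim W_{s-1}$, respectively. If $s=t_ak$, then
$\PP_1$ is the Demazure module $U^+u_{k(\La_0-\xi_a)}$.
\end{lemma}
\begin{proof}
Dimensions can only increase at $v=1$. There we obtain lowest weight modules
over the (twisted) current algebra, with generator killed by the $x^+_{b,0}$,
$b\ne a$. The other relations are $x^+_{a,1}$ and $(x^+_{a,0})^{s+1}$ for
$\PP_1$, and $x^+_{a,2}$ and $(x^+_{a,0})^{2s+1}$ for $\PP_2$. For $\PP_3$ one
adds $(x^+_{a,1})^s$.

In untwisted types, Garland's identity shows that these imply the relations of
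\cite[Theorem B]{Na2}. Those relations present the graded limit of $W_s$ and
the fusion products $W_s*W_s$ and $W_{s+1}*W_{s-1}$. In twisted types, the
first two modules are Demazure modules, and the third is the quotient of the
second by a Demazure submodule. Their dimensions are as stated by \cite{KV},
since the graded and quantum KR modules have equal dimension \cite{H2,Li2}.
Finally, if $s=t_ak$ then $\PP_1$ surjects onto the Demazure module, and the two
agree at $v=1$ \cite{FL,KV}.
\end{proof}

\begin{lemma}\label{lem:rank1}
Let $W$ be a simple tensor product of KR modules, with $n_a$ factors at node
$a$. In the depths $j\alpha_a$, the graded dimension of $\gr W$ is the energy
generating function of the corresponding crystal of type $A^{(1)}_1$, with $q$
replaced by $q^{t_a^\vee}$. In particular:
\begin{enumerate}
\item $\gr W$ is a quotient of $\HH(\sum n_a\xi_a)$.
\item In depth $s\alpha_a$, $\gr(W_s\otimes W_s)$ has one basis vector in each
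of the degrees $0,t_a^\vee,\dots,st_a^\vee$. For
$\gr(W_{s+1}\otimes W_{s-1})$ the last degree is missing.
\end{enumerate}
Hence $\gr W_s=\PP_1$ and $\gr(W_{s+1}\otimes W_{s-1})=\PP_3$. Also
$\gr(W_s\otimes W_s)=\PP_2$.
\end{lemma}
\begin{proof}
By the Drinfeld triangular decomposition, $F^k$ in these depths is spanned by
monomials in the $x^+_{a,j}$, $j\ge0$, of degree at most $k$, applied to $u$. So
(K4) reduces us to type $A^{(1)}_1$. There all KR modules are polarized and
tight, and Proposition \ref{prop:tensor} applies. The generating function in
depth $\alpha_1$ is $1+q+\dots+q^{n_1-1}$, which gives (1). Part (2) is the
familiar local energy of two factors. The three graded modules are therefore
quotients of the $\PP_i$, and Lemma \ref{lem:P} gives equality.
\end{proof}

A spanned tensor product is simple, being polarized and cyclic. So Lemma
\ref{lem:rank1} applies to it.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

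Let $B(L)$ be the crystal of $\bigotimes(W^a_s)^{\otimes L^{(a)}_s}$. Define
power series in the $e^{\alpha_a}$ by
\[
\chi(L)=\sum_{b\in B(L)}q^{D(b)}e^{\la_L+\wt(b)},\qquad
\psi(L)=\frac{\sum_\nu M_\nu e^{|\nu|}}{\prod_{\alpha>0}(1-e^\alpha)}.
\]
The product is over the classical positive roots, and the sum is over all $\nu$.
We establish the following statements in turn.
\begin{enumerate}
\item[(I)] Every KR module is polarized and tight.
\item[(II)] Equation \eqref{eq:natural} holds for some $b^\natural$ with
$\vp(b^\natural)\le\ell\La_0$.
\item[(III)] $\chi(L)=\psi(L)$ for all $L$.
\end{enumerate}
Statement (I) and Proposition \ref{prop:tensor} give part (1) of the theorem.
For dominant $\la$, the coefficient of $e^{\la_L-\la}$ in
$\chi(L)\prod(1-e^\alpha)$ counts the classical components of lowest weight
$-\la$ by energy. So (III) gives part (3), since the fermionic formula is
invariant under the diagram automorphism $-w_0$. The rest of part (2) is proved
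in section \ref{subsec:level}.

\subsection{Proof of (I)}
For $s=1$, (K1) shows that $\LL\cap F^k$ is spanned by the $G(b)u$ of degree at
most $k$. By Lemma \ref{lem:H}(3), the leading terms of the $E^\bc u$ then span
$\gr\LL$. Induction on $k$ shows that $W_1$ is tight.

Now suppose that $W_{s-1}$ and $W_s$ are tight, where $W_0$ is trivial. Write
\[
\kappa=\kappa_a,\qquad Z(x)=W_s(x)\otimes W_s(x^{-1}),\qquad
Y=W_{s+1}\otimes W_{s-1}.
\]
By Proposition \ref{prop:tensor}(3), $Z(x)$ is cyclic for $\val x\ge0$. So (K2)
gives an exact sequence $0\to S\to Z(\kappa)\to Y\to0$.

\subsubsection*{Step 1: $W_{s+1}$ is polarized}
Let $R_x\colon Z(x)\to Z(x^{-1})$ be the normalized $R$-matrix. It is regular
for $\val x\ge0$, and $(w,w')_x=(w,R_xw')$ is an invariant form on $Z(x)$. At
$x=1$ it is the product form, which is positive definite. By (K2) it is
nondegenerate for all $x\in K$ with $\kappa<x\le1$. As $K$ is real closed, it is
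positive definite for these $x$ and semidefinite at $x=\kappa$. Its radical at
$\kappa$ is $S$, because a cyclic module with a nondegenerate invariant form is
simple. Thus $Y$ is polarized. By uniqueness its form is the product of the
forms in (K1), so $W_{s+1}$ is polarized.

\subsubsection*{Step 2: $W_{s+1}$ is spanned}
Let $w_b(x)\in Z(x)$ be the basis of Proposition \ref{prop:tensor}(2), and let
$\Gamma(x)$ be its Gram matrix. The entries of $\Gamma$ are Laurent
polynomials, and
\[
\det\Gamma(x)=P(x,x^{-1})P(x^{-1},x)\equiv1 .
\]
The zeros of this determinant are points where $Z(x)$ is not simple. By (K2)
there are none with $|\val x|<\val\kappa$. By the Newton polygon,
$\det\Gamma(v^c)$ is a unit for rational $c$ with $0\le c<\val\kappa$, and
$\det\Gamma(\kappa x)$ has coefficients in $A$ and nonzero reduction.

For these $c$ the module $Z(v^c)$ is polarized. Its lattice contains the
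$w_b(v^c)$ by Lemma \ref{lem:theta}, so they form a basis of that lattice. In
the basis $w_b(x)$, the matrix entries of the Kashiwara operators are rational
functions without poles for $\val x\ge0$. They lie in $A$ at all these $v^c$,
and hence also at $\kappa$. Therefore
\[
\LL_\kappa=\bigoplus_bA\,w_b(\kappa)
\]
is a crystal lattice of $Z(\kappa)$. For the same reason $\Gamma(\kappa x)$ has
entries in $A[x^{\pm1}]$.

By the last statement of (K2), $\det\Gamma$ vanishes at $\kappa$ to order
$\dim S$. It has no other zero in $\kappa(1+\mm)$. So the reduction of
$\det\Gamma(\kappa x)$ vanishes at $x=1$ to order $\dim S$, and the reduction of
$\Gamma(\kappa)$ has rank at least $\dim Y$. This shows that $\LL_\kappa$ maps
onto the lattice $\LL(Y)$. Thus $Y$ is spanned.

Let $C$ be the span of the classes obtained from $u\in W_{s+1}$ by Kashiwara
operators. The tensor product of $C$ with the reduction of $\LL(W_{s-1})$ is
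stable under the $\theta_{i,c}$ and contains the $u_m$. So it is the whole
reduction of $\LL(Y)$. Hence $W_{s+1}$ has a pseudobase, and its elements
terminate by \eqref{eq:emax}.

\subsubsection*{Step 3: $Y$ is tight}
By Proposition \ref{prop:tensor}(2) and Lemma \ref{lem:rank1} we have
$\gr Z(\kappa)=\PP_2$ and $\gr Y=\PP_3$. The lattice $\gr\LL_\kappa$ is spanned
by the leading terms of the $E^\bc u$. By Lemma \ref{lem:H}(3) it is the
$A$-span of the canonical basis of $\PP_2$. The kernel of $\PP_2\to\PP_3$ is
$\gr S=U^+y$, where $y$ is the canonical basis vector spanning the weight space
$s(\alpha_a+t_a^\vee\delta)$.

Lift $y$ to $\LL_\kappa$ in depth $s\alpha_a$. In this depth $Y$ is tight, by
Proposition \ref{prop:tensor}(2), and it lies in filtration degree less than
$st_a^\vee$. So we can correct the lift by elements of $\LL_\kappa$ of lower
degree, to get a vector $u_S\in S\cap\LL_\kappa$ with leading term $y$. This is
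the lowest weight vector of the simple module $S$, so it is extremal. Equation
\eqref{eq:theta} and Lemma \ref{lem:theta} give $E^\bc u_S\in\LL_\kappa$ for all
$\bc$. Hence $E^\bc y\in\gr\LL_\kappa$, and by Lemma \ref{lem:H}(3) also
$G(b)y\in\gr\LL_\kappa$.

The coefficients of $G(b)y$ in the canonical basis of $\PP_2$ are bar-invariant
Laurent polynomials. We have just shown that they lie in $A$, so they are
constants. Consequently
\[
\gr S\cap\gr\LL_\kappa=\sum_bA\,G(b)y=\sum_\bc A\,E^\bc y,
\]
and each homogeneous element of this lattice is the leading term of an element
of $S\cap\LL_\kappa$.

Now take $w\in\LL(Y)\cap F^k$, and choose a preimage in $\LL_\kappa$ of least
filtration degree. If that degree exceeded $k$, its leading term would lie in
$\gr S$, and we could lower the degree. So $w$ is an $A$-combination of the
images of the $w_b$ with $D(b)\le k$. Thus $Y$ is tight. If $s=1$ we are done.

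\subsubsection*{Step 4: $W_{s+1}$ is tight}
Form $\NN$ and $P$ for the pair $W_{s+1},W_{s-1}$. By Proposition
\ref{prop:tensor}(2), $\NN/(z_1,z_2)\NN$ agrees with $\gr Y=\PP_3$ in all depths
$j\alpha_i$. All relations of $\PP_3$ lie in these depths or outside $\Qb_+$.
So $\NN/(z_1,z_2)\NN$ is a quotient of $\PP_3$, and hence equals it. By Step 3
the $w_b$ generate $\NN$. The nonzero roots of $P(z,1)$ are therefore the $z$
for which $W_{s+1}(z)\otimes W_{s-1}$ is not cyclic.

No such $z$ has positive valuation. Indeed, if $\val z>0$ then
$W_{s-1}(z)\otimes W_{s+1}$ is cyclic by Proposition \ref{prop:tensor}(3), so
its $R$-matrix is regular. The transpose of that matrix is the $R$-matrix from
$W_{s+1}(1)\otimes W_{s-1}(z^{-1})$, and (K3) applies. Since
$P(z,1)\equiv\pm z^d$ with
\[
d=\dim W_{s-1}\sum_{b\in B(W_{s+1})}D(b),
\]
it follows that $P(z,1)$ vanishes at $0$ to order exactly $d$.

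We compute this order in a second way. Write $W'=W_{s-1}$. We claim that
$(\gr W_{s+1})\otimes W'$ is generated over $U^+$ by $u\otimes u$. By (K5) its
composition factors are weight shifts of $W'$. If the claim failed, some
nonzero map to one of them would kill $u\otimes u$. By adjunction we would get
a nonzero map $g$ from $\gr W_{s+1}$ to a weight shift of $W'\otimes W'^*$. By
(K5) its image is a $U$-module on which $U^+$ acts nilpotently, so it consists
of invariants. Then $g$ is determined by $g(u)$, which is a nonzero multiple of
the identity of $W'$. So $u\otimes u$ is not killed, and the claim holds.

By Nakayama's lemma, $\NN$ agrees with $K[z]U^+u\otimes W'$ after localizing at
$(z_1,z_2)=(0,1)$. So the order of vanishing is
$\dim W_{s-1}\sum_kk\dim(F^k/F^{k-1})$, with $F$ the filtration of $W_{s+1}$.
Comparison with $d$ forces equality in all the inequalities
$\dim F^k\ge\#\{b\mid D(b)\le k\}$. This proves (I).\qed

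\subsection{Proof of (II)}
Let $W=W^a_s$ have crystal $B$, and let $\ell=\lceil s/t_a\rceil$.

\begin{lemma}\label{lem:arrow}
If $\ve_0(b)>\ell$, then $D(\et_0b)=D(b)+1$. The same holds in any tensor
product whose factors all have $\lceil s/t_a\rceil\le\ell$.
\end{lemma}
\begin{proof}
In this proof, weight means $h_0$-weight. We have $\gr W=\PP_1$, and $\gr\LL$ is
spanned by its canonical basis, which is indexed by
\[
B_s=\{b\in B(\xi_a)\mid\ve_a^*(b)\le s\}.
\]
On $B(\infty)$, let $\et_0$ be the operator corresponding to left
multiplication by $e_0$. The complement of $B_s$ is stable under $\et_0$. We
first show:
\begin{equation}\label{eq:string}
\text{if $b\in B_s$ has weight $-n\le-\ell$ in $W$, then
$\et_0^{\,n-\ell}b\in B_s$.}
\end{equation}
If $s=t_a\ell$, then $\PP_1$ is a Demazure module of level $\ell$, so
$e_0^{n-\ell}$ is injective on the weight $-n$. The image is spanned by the
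basis elements lying at least $n-\ell$ steps along their strings. Counting them
gives \eqref{eq:string}. In general put $t=t_a$. By Lemma \ref{lem:H}(2) we have
$B_s=S_t^{-1}B_{ts}$. The first case gives $\et_0^{\,tn-s}S_tb\in B_{ts}$, and
$t(n-\ell)\le tn-s$. This proves \eqref{eq:string}.

Take the string decomposition of the lattice of $U^+$ with respect to $e_0$. By
\eqref{eq:string} it yields homogeneous $x_j\in\gr\LL$, of degree $d_j$ and
weight $-n_j\le-\ell$, with two properties. The vectors $e_0^{(k)}x_j$, for
$0\le k\le n_j-\ell$, are part of a basis of $\gr\LL$. They span all weights
$\le-\ell$. Lift each $x_j$ to $y_j\in\LL\cap F^{d_j}$.

Let $W^{\ge n}$ be the sum of the simple submodules of highest weight at least
$n$ for the $\mathfrak{sl}_2$ at node $0$. Consider a weight $p\equiv n\pmod2$
with $n\ge\max(|p|,p+2\ell)$. The vectors $e_0^{(k)}y_j$ of weight $p$ with
$n_j\ge n$ have independent leading terms, and their number is $\dim W_{-n}$.
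So they form a basis of $W_p^{\ge n}$.

We show by descending induction on $n$ that $W^{\ge n}_p$ is spanned by part of
a basis of $\LL$ adapted to the filtration. Let $n_j=n$ and $k=(n+p)/2$. Modulo
$W^{\ge n+2}$ we have $e_0^{(k)}y_j=\et_0^{\,k}y_j$. This class lies in the
image of $\LL$ and in the image of $F^{d_j+k}$. By the inductive hypothesis it
lifts to $\LL\cap F^{d_j+k}$. The leading term of the lift is $e_0^{(k)}x_j$
modulo the leading terms already obtained. This completes the induction.

Reduce modulo $\mm$. The space $W_p^{\ge n}/W_p^{\ge n+2}$ has a basis adapted
to the filtration, consisting of the $\et_0^{\,k}y_j$ with $n_j=n$, in degrees
$d_j+k$. It also has a basis of crystal elements, and by tightness these are
adapted to the filtration with degrees given by $D$. Compare this with the case
$k=0$. If $b$ is the bottom of a $0$-string with $\ve_0(b)=n$, we get
$D(\et_0^{\,k}b)=D(b)+k$ for $0\le k\le n-\ell$. This is the first claim.

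For a product, $D(b\otimes b')=D(b)+H(b\otimes b')+D(\tilde b')$, where
$b\otimes b'\mapsto\tilde b'\otimes\tilde b$. Suppose that
$\ve_0(b\otimes b')>\ell$, and that $\et_0$ acts on the left factor in $r$ of
the two orders. Then $D(b)+D(\tilde b')$ increases by $r$, and $H$ increases by
$1-r$. The second claim follows by induction on the number of factors.
\end{proof}

Call a step $b\mapsto\et_ib$ \emph{admissible} if $\ve_i(b)>\ell\delta_{i0}$.
As $D$ is bounded, every sequence of admissible steps ends, at an element $m$
with $\ve(m)\le\ell\La_0$.

Reversing all arrows turns $B$ into another KR crystal, by the Chevalley
involution. So $D'(x)=H(x\otimes u)$ is constant on classical components, and
$D'(\ft_0x)=D'(x)+1$ when $\vp_0(x)>\ell$. Starting from $u$, apply operators
$\ft_i$ with $\vp_i>\ell\delta_{i0}$ for as long as possible. Call the result
$b^\natural$. Then $\vp(b^\natural)\le\ell\La_0$.

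Let $\ve(m)\le\ell\La_0$. Along the path from $u$ to $b^\natural$, each operator
acts on the left factor of $x\otimes m$. Hence $H(x\otimes m)-D'(x)$ is constant
along it, and
\[
H(b^\natural\otimes m)=D'(b^\natural)+D(m).
\]
Likewise, admissible steps act on the right factor of $b^\natural\otimes b$, so
they preserve $H(b^\natural\otimes b)-D(b)$. This difference therefore equals
$D'(b^\natural)$ for every $b$, which is \eqref{eq:natural}.\qed

\subsection{Proof of (III)}
A subscript $\beta$ denotes the coefficient of $e^\beta$.

\begin{lemma}\label{lem:poly}
Let $L$ range over the matrices supported on a fixed finite set. Then
$\chi(L)_\beta$ and $\psi(L)_\beta$ are Laurent polynomials in the
$q^{L^{(a)}_s}$, with coefficients in $\mathbb Q((q^{-1}))$.
\end{lemma}
\begin{proof}
This is clear for $\psi$. Let $B=B(L)$, and let $C$ be the crystal of
$\bigotimes_aW^a_1$. Let $\Pi$ be the set of sequences
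$p=p_1\otimes p_2\otimes\cdots$ in $C$ with almost all $p_i=u$. Put
$\rho(p)=\sum_iiH(p_i\otimes p_{i+1})$.

Only finitely many $p$ of a given depth have $\rho(p)$ below a given bound. To
see this, consider a maximal run of entries different from $u$. Let $h$ be the
sum of $H$ along the run and its two neighbours. Place the run inside a long
string of $u$'s, with $r$ of them to its right. By \eqref{eq:energy} the result
has energy $rh$ plus a constant. Since $D\ge0$ we have $h\ge0$. If $h=0$ we
would get arbitrarily many distinct $E^\bc$ of the same weight. So $h\ge1$, and
$\rho$ grows with the position of each run.

Next let $b\otimes u\mapsto c\otimes b'$ under $B\otimes C\to C\otimes B$, with
$b\ne u$. If $c\ne u$, then $b'$ has smaller depth than $b$. If $c=u$, then
$\bc(b')=\bc(b\otimes u)$. This is lexicographically smaller than $\bc(b)$ by
\eqref{eq:emax}, because $u\in C$ has regular weight. So an element of $B$ that
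is moved to the right through enough copies of $u$ becomes $u$. Consequently the
isomorphisms $C^{\otimes r}\otimes B\to B\otimes C^{\otimes r}$, for large $r$,
define a bijection
\[
\Pi\to B\times\Pi,\qquad p\otimes u\mapsto b\otimes p'.
\]

We compare energies using \eqref{eq:energy}. For large $r$,
\begin{align*}
D(p\otimes u)&=rh-\rho(p)+\sum_{a,s}L^{(a)}_sE_{a,s}(p),\\
D(b\otimes p')&=rh'-\rho(p')+D(b).
\end{align*}
Here $h$ and $h'$ do not depend on $r$, and $E_{a,s}(p)$ is the contribution of
one factor $u\in W^a_s$ placed after $p$. The two energies agree for all large
$r$, so $h=h'$. Summing over $p$ gives
\begin{equation}\label{eq:product}
\chi(L)\,\Phi(0)=\Phi(L),\qquad
\Phi(L)=\sum_{p\in\Pi}q^{-\rho(p)+\sum L^{(a)}_sE_{a,s}(p)}\,
e^{\mathrm{depth}(p)}.
\end{equation}
Finally, place many factors $u\in W^a_s$ after $p$, and apply Lemmas
\ref{lem:H}(1) and \ref{lem:rank1}(1). This gives
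$0\le E_{a,s}(p)\le(\xi_a|\mathrm{depth}(p))$. Since $\Phi(0)$ has constant term
$1$, the lemma follows.
\end{proof}

In a depth $j\alpha_a$ we have $\chi=\psi$. For large $L^{(a)}_1$ this is Lemma
\ref{lem:rank1} together with $X=M$ in type $A^{(1)}_1$. Lemma \ref{lem:poly}
extends it to all $L$.

Suppose that $L^{(a)}_s\ge2$. Let $L'$ be obtained by replacing two factors
$W^a_s$ with $W^a_{s+1}$ and $W^a_{s-1}$. We call $L\to L'$ a \emph{move}; it
preserves $\la_L$. Let $L''$ be obtained by replacing the same two factors with
those of $S$. Put $\vartheta=t_a^\vee(\gamma^{(a)}_s-s)$, computed for $L$.

Passing to $L'$ lowers $\gamma^{(a)}_s$ by one and changes no other
$\gamma^{(b)}_i$. By the explicit form of $S$ \cite{H1,H2}, passing to $L''$
changes all $p^{(b)}_i$ exactly as increasing $m^{(a)}_s$ by one does. So the
$q$-Pascal rule gives the recursion of \cite{HKOTY,HKOTT}:
\begin{equation}\label{eq:rec}
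\psi(L)=\psi(L')+q^\vartheta e^{s\alpha_a}\psi(L'').
\end{equation}

\begin{lemma}\label{lem:ineq}
The series
$\bigl(\chi(L)-\chi(L')-q^\vartheta e^{s\alpha_a}\chi(L'')\bigr)/(1-q)$ is a
polynomial with nonnegative coefficients.
\end{lemma}
\begin{proof}
Let $W'$ be the product of the remaining factors, twisted by $v^{-r}$ with $r$
large. Consider
\[
0\to S\otimes W'\to Z(\kappa)\otimes W'\to Y\otimes W'\to0.
\]
Since $S$ is simple, its factors may be ordered by decreasing valuation of their
parameters. By Proposition \ref{prop:tensor}, all three modules are cyclic, and
their filtrations have characters $\chi(L'')$, $\chi(L)$ and $\chi(L')$. In
depth $s\alpha_a$ we know that $\chi=\psi$. So \eqref{eq:rec} shows that the
lowest vector of $S\otimes W'$ lies in $F^\vartheta$. Hence
\[
\dim F^k(Z(\kappa)\otimes W')\ge\dim F^k(Y\otimes W')
+\dim F^{k-\vartheta}(S\otimes W')
\]
in each depth, with equality for large $k$.
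\end{proof}

Suppose that (III) fails. Choose $\beta$ minimal such that
$\Delta(L)=\chi(L)_\beta-\psi(L)_\beta$ is nonzero for some $L$. Put
$g(L)=-\frac{d}{dq}\Delta(L)\big|_{q=1}$. By minimality, \eqref{eq:rec} and
Lemma \ref{lem:ineq}, every move satisfies
\begin{equation}\label{eq:mono}
g(L)\ge g(L'),\qquad\text{with equality only if }\Delta(L)=\Delta(L').
\end{equation}

The function $g$ is a polynomial of bounded degree in the infinitely many
variables $L^{(a)}_s$. For $\psi$ this is clear. For $\chi$, each summand of
\eqref{eq:energy} involves one or two factors after a reordering. So the
derivative of $\chi(L)$ at $q=1$ is the product of the characters of the factors
times a series quadratic in $L$.

Let $d$ be the degree of $g$, and let $|L|$ be the number of factors. On the set
$|L|\le d$ the function $g$ is bounded. Indeed, $\psi(L)_\beta$ takes finitely
many values there, and so does $\chi(L)_\beta$, by Lemma \ref{lem:rank1}(1).
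Newton's interpolation formula now gives
\begin{equation}\label{eq:growth}
|g(L)|\le c\,(1+|L|)^d\qquad\text{for all }L,
\end{equation}
with a constant $c$.

Fix $s_0$. Let $\mathcal C$ be the set of $L$, supported on $s\le s_0$, such
that $\la_L-\beta$ is dominant and $L$ is reached by moves from a matrix $L^0$
supported on $s=1$. By reversing moves, we see that $\mathcal C$ contains the
lattice points of a translate of a full-dimensional cone: it suffices that
$L^{(a)}_1\gg L^{(a)}_2\gg\cdots$ for each $a$. By (II) and the known case
$s=1$, we have $\Delta(L^0)=0$. So $g\le0$ on $\mathcal C$.

Moves increase $\sum s^2L^{(a)}_s$, which is bounded for fixed $\la_L$. So from
$L\in\mathcal C$ we can reach a matrix $L^1$ with all entries at most $1$. It
has $|L^1|=O(|L|^{1/2})$. By \eqref{eq:mono} and \eqref{eq:growth},
\[
0\ge g(L)\ge g(L^1)\ge-O(|L|^{d/2})\qquad\text{on }\mathcal C.
\]
Thus $g$ has degree at most $d/2$ in the variables with $s\le s_0$. As $s_0$ is
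arbitrary, $g$ is constant. By \eqref{eq:mono}, $\Delta$ is then invariant under
moves, so it vanishes on $\mathcal C$. By Lemma \ref{lem:poly} it vanishes
identically. This contradiction proves (III).\qed

\subsection{Level and perfectness}\label{subsec:level}
Let $B$ be the crystal of $W^a_s$, and put $\sigma=s/t_a$. We first bound the
energy on $B^{\otimes N}$. Given $\nu$, put
$\zeta(x)=\sum_bt_b\alpha_b\sum_{k>t_bx}m^{(b)}_k$. Then
$cc(\nu)=\frac12\int_0^\infty|\zeta|^2dx$. If all $p^{(b)}_i\ge0$, the degree of
$M_\nu$ is $\int_0^\sigma(N\xi_a|\zeta)\,dx-cc(\nu)$. So part (3) of the theorem
gives
\begin{equation}\label{eq:bound}
D\le\tfrac12\sigma N^2|\xi_a|^2\qquad\text{on }B^{\otimes N}.
\end{equation}

Let $x\in B$, and let $\La=\vp(x)$ have level $k$. Then $k>0$, as $B$ is
connected. For $p\in B^{\otimes N}$ put
\[
D_x(p)=NH(x\otimes p_1)+\sum_{j<N}(N-j)H(p_j\otimes p_{j+1})=D(p)+O(N),
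\]
and let $\mu(p)=\La+\wt(p)+D_x(p)\delta$. Suppose that
$\langle h_i,\mu(p)\rangle=-r<0$. Then $\et_i^{\,r}$ acts on the second factor
of $x\otimes p$, and each application of $\et_0$ raises $D_x$ by one. So
$\mu(\et_i^{\,r}p)=s_i\mu(p)$. Starting from $u^{\otimes N}$, we reach a $p$
with $\mu(p)$ dominant and of the same norm. Its classical part is bounded
independently of $N$, so
\[
\sigma^2N^2|\xi_a|^2=2kD(p)+O(N).
\]
With \eqref{eq:bound} this gives $k\ge\sigma$. Together with (II), it follows
that $B$ has level $\ell$ and that $\vp(b^\natural)=\ell\La_0$.

Now let $s=t_a\ell$. For a crystal $B'$, let $n(\La,B')$ be the number of its
elements with $\ve\le\La$. By Lemmas \ref{lem:P} and \ref{lem:rank1}, $\gr W_s$
is a Demazure module in $V(\ell\La_j)$ for a special node $j$, and the lattices
correspond. Consider a dominant weight $\mu$ of this module. The elements of $B$
in this weight with $\ve_i>\ell\delta_{i0}$ are those with
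$\vp_i>\langle h_i,\mu\rangle$. They span the reduction of
$e_i^{\langle h_i,\mu\rangle+1}\gr W_s$. For $i=0$ this follows from the proof
of Lemma \ref{lem:arrow}, and for $i\ne0$ from complete reducibility. By the
string property of Demazure crystals \cite{Ka1}, the same subspace is spanned by
the elements of the Demazure crystal with $\ve_i>0$. Passing to the quotient by
all these subspaces, we get $n(\ell\La_0,B)=1$. The unique element counted has
$\vp=\ell\La_j$.

Let $\La$ be dominant of level $\ell$, and put
$B'=\bigotimes_{i\in\I}(B^{i,1})^{\otimes\langle h_i,\La\rangle}$. The
combinatorial $R$-matrix gives
\[
\sum_{\ve(b')\le\ell\La_0}n(\ell\La_0+\wt(b'),B)=n(\ell\La_0,B'\otimes B)
=n(\ell\La_j,B')=n(\ell\La_0,B').
\]
The last equality holds because $B'$ is invariant under the diagram
automorphisms in the extended affine Weyl group. Each term on the left is
positive, since admissible steps from $b'\otimes b$ act on $b$ and must end, by
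Lemma \ref{lem:arrow}. So each term equals $1$. Taking $b'$ of highest weight
gives $n(\La,B)=1$.

Thus $\ve$ is a bijection from the minimal elements of $B$ to the dominant
weights of level $\ell$. Reversing arrows gives the same for $\vp$. As
$B\otimes B$ is connected, $B$ is perfect. This completes the proof of Theorem
\ref{thm:main}.\qed

\end{document}
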